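\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Av}{\mathbf E}
\newcommand{\N}{\mathfrak N}
\newcommand{\OO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fx}{\mathfrak x}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
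\renewcommand{\phi}{\varphi}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\title{Non-vanishing of almost all ring class twists on $\GL(2)$ over a CM field with an application to ranks of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Pi$ be a cohomological cusp form of balanced weight on $\GL(2)$ over a CM field. We show that $L(1/2,\Pi\otimes\Omega)\neq0$ for $100\%$ of the ring class characters $\Omega$ for which the functional equation does not force a zero. No self-duality is assumed. For Hilbert modular forms of parallel weight two, $100\%$ of the forced zeros are simple. We deduce power-saving estimates for ranks of elliptic curves over ring class fields. The main new tool is a fourth moment bound for averages over circles in a finite M\"obius plane.
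\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Let $E$ be a CM extension of a totally real field $F$. Feigon and Whitehouse \cite{FW} found an exact formula for the average of $L(1/2,\pi_E\otimes\Omega)$ over the Hilbert newforms $\pi$ of a given weight and level. It produces non-zero central values once the level is large in terms of $\Omega$. The arithmetic of a single form leads to the opposite problem, in which $\pi$ is fixed and $\Omega$ varies. One expects almost every twist to vanish to the least order that its functional equation allows. In this paper we prove results of this kind, also for forms over $E$ that do not come from $F$.

For an ideal $\fc$ of $\OO_F$, of norm $|\fc|$, put
\[
G_\fc=\Pic(\OO_F+\fc\OO_E)/\Pic(\OO_F),
\]
and let $E[\fc]/E$ be the corresponding class field. A \emph{ring class character} is a character of some $G_\fc$, and the largest such ideal $\fc$ is its conductor. Our standing assumptions are as follows.
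\begin{itemize}
\item $\Pi$ is a unitary cuspidal automorphic representation of $\GL(2,\A_E)$, of conductor $\N$.
\item $\Pi$ is cohomological of \emph{balanced} weight. This means that its parameter at each infinite place $v$ is $(z/\bar z)^{a_v}\oplus(z/\bar z)^{-b_v}$ with $a_v,b_v\in\{\frac12,\frac32,\dots\}$.
\item The conductors $\fc$ are prime to $\N$.
\end{itemize}
One example is the setting of \cite{FW}: $\Pi=\pi_E\otimes\Omega_0$, where $\pi$ is a Hilbert newform of weight $(2k_v)$ without CM by $E$, and $\Omega_0$ is anticyclotomic with weights $|m_v|<k_v$. Other examples come from Bianchi newforms of even weight and from modular elliptic curves over $E$ without CM.

We call $\Pi$ conjugate self-dual if its conjugate over $F$ is its contragredient $\tilde\Pi$. Put $j(\Omega)=1$ if $\Pi$ is conjugate self-dual and $\Pi\otimes\Omega$ has root number $-1$, and put $j(\Omega)=0$ otherwise. We call $\Omega$ \emph{exceptional} in either of two cases:
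\begin{enumerate}
\item $j(\Omega)=0$ and $L(1/2,\Pi\otimes\Omega)=0$;
\item $j(\Omega)=1$, $\Pi=\pi_E$ with $\pi$ of parallel weight two on $\PGL(2,\A_F)$, and $L'(1/2,\Pi\otimes\Omega)=0$.
\end{enumerate}
Let $\cR(X)$ be the set of ring class characters whose conductor has norm at most $X$.

\begin{theorem}\label{thmdensity}
The proportion of exceptional characters in $\cR(X)$ tends to $0$ as $X\to\infty$.
\end{theorem}

This follows from a statement about individual characters.

\begin{theorem}\label{thmorder}
For each $\beta>0$ there is a $\delta>0$ such that, for large $X$, all but $\beta X$ of the ideals $\fc$ with $|\fc|\le X$ have the following two properties. No character of $G_\fc$ of order at least $X^{1-\delta}$ is exceptional. Only $O(X^{1-\delta/2})$ characters of $G_\fc$ have smaller order.
\end{theorem}

When $\Pi=\pi_E$ and $\fc$ runs through the powers of one prime, the corresponding problem is Mazur's conjecture. It was treated by Rohrlich \cite{Ro} in the CM case, and by Vatsal \cite{Va}, Cornut \cite{Co} and Cornut--Vatsal \cite{CV} in general. Less is known when the ramified primes vary. For class group characters of $\Q(\sqrt{-d})$, Michel and Venkatesh \cite{MV07} and Templier \cite{Te} obtain a number of non-zero values, respectively derivatives, that is a small power of $d$. Burungale and Tian \cite{BT} show that such counts tend to infinity over CM fields, and Zhang \cite{Zh} shows that certain sums of Heegner points of large prime conductor are non-torsion. These results do not give a positive proportion, and they concern self-dual $L$-functions. The model for Theorem \ref{thmorder} is Chinta's theorem \cite{Ch} on Dirichlet twists of large order.

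The application to elliptic curves is as follows.

\begin{corollary}\label{corrank}
Let $A$ be a modular elliptic curve without CM. For each $\beta>0$ there is a $\delta>0$ such that, for large $X$ and all but $\beta X$ of the ideals $\fc$ prime to the conductor of $A$ with $|\fc|\le X$, the following hold.
\begin{enumerate}
\item If $A$ is defined over $E$ and is not $E$-isogenous to its conjugate, then
\[
\ord_{s=1}L(s,A/E[\fc])\ll X^{1-\delta}.
\]
\item If $A$ is defined over $F$, then both $\rank A(E[\fc])$ and $\ord_{s=1}L(s,A/E[\fc])$ equal
\[
\#\{\Omega\in\widehat{G_\fc}:j(\Omega)=1\}+O(X^{1-\delta}).
\]
\end{enumerate}
In the second case the rank part of the Birch and Swinnerton-Dyer conjecture holds for $100\%$ of the twists of $A$ by characters in $\cR(X)$.
\end{corollary}

\subsection{About the proof}

\subsubsection{Galois conjugation}

Following Rohrlich and Chinta, we use the fact that being exceptional is invariant under Galois conjugation of $\Omega$. It is then enough to evaluate a first moment over one Galois orbit. Let $\lambda(\fn)$ be the Hecke eigenvalues of $\Pi$. The approximate functional equation leads to the sums
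\begin{equation}\label{eqbarrier}
\sum_{\fn\in g,\ N\fn\asymp|\fc|^2}\lambda(\fn)N\fn^{-1/2},\qquad g\in G_\fc.
\end{equation}
Such a sum has about $|\fc|$ terms, each of size about $|\fc|^{-1}$. The Ramanujan conjecture and the Lindel\"of hypothesis each give the bound $|\fc|^\eps$, whereas we need a negative power of $|\fc|$.

For $\Pi=\pi_E$ these sums govern the mixing conjecture of Michel and Venkatesh, where the known approaches through sieves or fractional moments save a power of a logarithm \cite{Kh,BBK,BM}. That would not suffice here. The group $G_\fc$ is typically too far from cyclic, and for general $\Pi$ the central values have no positivity.

\subsubsection{The case of an imaginary quadratic field}

Take $F=\Q$. As in the $q$-analogue of van der Corput's method (compare \cite{BMi}), we use a factorization $c=qr$, with $r$ an inert prime of size a small power of $c$. The congruence modulo $r$ in \eqref{eqbarrier} can be built into a vector $\phi_r$ of $\Pi$. Cauchy's inequality, applied on average over $q$, then bounds the square of \eqref{eqbarrier} by roughly $r^{1/2}\|\phi_r\|_4^2$. Since $\phi_r$ is bounded and $\|\phi_r\|_2^2\asymp r^{-1}$, interpolation gives only $O(1)$ again.

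The value of $\phi_r$ at a point is the average of a bounded function on $\PP^1(\mathbf F_{r^2})$ over a circle. We show that for \emph{every} bounded function of mean zero these averages beat the interpolation bound in $L^4$ by a power of $r$. This can be regarded as a finite field relative of local smoothing for circular means. The proof uses high moments, as in Karatsuba's method for double character sums, together with Xu's method of stratification \cite{Xu,FKMS}.

The average over $q$ must also cope with lattice vectors that have a large rational divisor. We handle these with the spectral expansion of $|\phi_r|^2$ and a second prime factor of $c$.

\subsection{About the paper}

\subsubsection{Summary of conditions}

The balanced weight condition extends the condition $|m_v|<k_v$ of \cite{FW}. It is needed for the Galois invariance of vanishing. For derivatives we know this invariance only in parallel weight two. In other weights with root number $-1$, our proof gives at least one simple zero in each Galois orbit covered by Theorem \ref{thmorder}.

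The conductor must have two prime factors of suitable sizes. Thus we prove nothing for prime conductors, and we give no rate in Theorem \ref{thmdensity}. The Ramanujan conjecture is not assumed.

\subsubsection{Outline of the paper}

Section \ref{notation} fixes notation and lists the facts about $L$-functions that we quote. Section \ref{circles} proves the estimate for circles, and Section \ref{ringclass} deduces the bound for \eqref{eqbarrier}. Section \ref{orbit} evaluates the first moment. The results stated above are proved in Section \ref{mainresults}.

\section{Notation}\label{notation}

Let $n=[F:\Q]$. A bar denotes the conjugation of $E/F$, and $N\fn$ is the absolute norm of an ideal of $E$. Implied constants may depend on $E$, $\Pi$, a small $\eps>0$ and the parameter $\eta$ introduced below. We write $U\preceq V$ for $U\ll X^{O(\eps)}V$. We put $\theta=7/64$, which is an admissible exponent towards the Ramanujan conjecture for $\GL(2)$ over $E$ \cite{BB}.

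Let $T_\fc=(\OO_E/\fc)^\times/(\OO_F/\fc)^\times$. The map $T_\fc\to G_\fc$ has bounded cokernel. It also has bounded kernel, because $u/\bar u$ is a root of unity whenever $u\OO_E$ is extended from $F$. For $\fp$ unramified, $T_\fp$ is cyclic of order $|\fp|\pm1$.

\subsection{Lattices}

Let $\fa$ belong to a fixed set of representatives for the ideal classes of $E$. A \emph{line} is a one-dimensional $F$-subspace of $E$. The \emph{height} of a rank one $\OO_F$-submodule $\cL\subset\fa$ is $H(\cL)=N(\cL\OO_E\fa^{-1})^{1/2}$. It is a constant multiple of the covolume of $\cL$ in its real span.

For $0\ne\alpha\in\fa$ put $H(\alpha)=H(F\alpha\cap\fa)$. An integral ideal of $E$ is \emph{primitive} if no prime of $F$ divides it. If $\alpha\fa^{-1}=\fv\fm$ with $\fv$ primitive and $\fm\subset\OO_F$, then $H(\alpha)^2=N\fv$. Let
\[
B_Z=\{x\in E\otimes\R=\C^n:|x_v|\le Z^{1/n}\text{ for all }v\}.
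\]

\begin{lemma}\label{lemlattice}
Let $\Lambda\subset\fa$ be an $\OO_F$-submodule of finite index $D$.
\begin{enumerate}
\item A rank one module $\cL$ has $O(Z/H(\cL))$ non-zero points in $B_Z$.
\item Either $\Lambda\cap B_Z$ lies in a line, or it has $O(Z^2/D)$ points.
\item The number of lines $\ell$ with $H(\ell\cap\Lambda)\le H$ is at most one or is $O(H^2/D)$.
\item There are $O(H^2)$ rank one submodules of $\fa$ of height at most $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $i$ vectors in $B_Z$ that are independent over $F$, multiplication by a $\Z$-basis of $\OO_F$ gives $in$ vectors in $B_{O(Z)}$ that are independent over $\R$. If the lattice points in a ball span the ambient space, their number is at most a constant times the volume divided by the covolume. This gives (1) and (2). By Minkowski's theorem $\cL$ has a non-zero point in $B_{O(H(\cL))}$, so (3) follows from (2). For (4), write $\cL=\fm(\ell\cap\fa)$ and sum (3) over $\fm$.
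\end{proof}

A \emph{lattice of level} $\fq$ is an $\OO_F$-module $\Lambda$ with $\fq\fa\subset\Lambda\subset\fa$ such that $\fa/\Lambda$ maps onto $\OO_F/\fq$. Lattices of levels $\fq$ and $\fq'$ intersect in a lattice whose level is the least common multiple $[\fq,\fq']$.

A \emph{class modulo} $\fq$ is the preimage in $\fa$ of an $(\OO_F/\fq)^\times$-orbit of generators of the $\OO_E$-module $\fa/\fq\fa$. The classes form a torsor under $T_\fq$. The class $t$ containing $\alpha_0$ satisfies
\begin{equation}\label{eqmobius}
\mathbf 1_t=\sum_{\fd\mid\fq}\mu(\fd)\mathbf 1_{\fd\alpha_0+\fq\fa},
\end{equation}
and each lattice on the right has level $\fq$.

\subsection{$L$-functions}

All $L$-functions are written without their archimedean factors. Fix a number field $K$ containing the rationality field of $\Pi$, and that of $\pi$ in the weight two case. We enlarge it so that $K\cap\Q^{\rm ab}=\Q(\mu_f)$ for some $f$. The \emph{conjugates} of $\Omega$ are its images under $\Aut(\C/K)$.

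\begin{fact}\label{factgalois}
The conjugates of an exceptional character are exceptional.
\end{fact}

For central values this follows from Hida's algebraicity theorem \cite{Hi}; it is also the case $\GL(2)\times\GL(1)$ of \cite[Theorem 1.1]{Ra}. For derivatives it follows from the Gross--Zagier formula of \cite[Theorem 1.2]{YZZ}, by which the derivative vanishes exactly when the $\Omega$-components of the CM points do.

Let $\omega$ be the central character of $\Pi$, let $L_\infty(s)=\prod_v\Gamma_\C(s+a_v)\Gamma_\C(s+b_v)$, and put
\[
\Gamma_\fc(s)=\big(|\Delta_E|\,N\N^{1/2}|\fc|^2\big)^sL_\infty(1/2+s)/L_\infty(1/2).
\]

\begin{fact}\label{factfe}
If $\Omega$ has conductor $\fc$, the entire function $\xi(s)=\Gamma_\fc(s)L(1/2+s,\Pi\otimes\Omega)$ satisfies
\[
\xi(s)=\epsilon_\fc\,\Omega(\N)\,\overline{\xi(-\bar s)},
\]
where $\epsilon_\fc$ has modulus one and depends only on $\Pi$ and $\fc$.
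\end{fact}

Indeed, the conductor of $\Omega$ as a Hecke character is $\fc\OO_E$, which is prime to $\N$. So the root number is $\epsilon(\Pi)\omega(\fc\OO_E)\Omega(\N)\epsilon(\Omega)^2$. Finally $\epsilon(\Omega)^2=1$, because $L(s,\Omega)=L(s,\Omega^{-1})$.

\begin{fact}\label{factasai}
Let $S_0$ be a finite set of primes of $F$ containing those below $\N$ and those ramified in $E$. Then
\[
D_0(s):=\sum_{\fm\subset\OO_F,\ (\fm,S_0)=1}\frac{\lambda(\fm\OO_E)}{|\fm|^{1+2s}}
=\frac{L^{S_0}(1+2s,\Pi,\As)}{L^{S_0}(2+4s,\omega|_{\A_F^\times})}.
\]
In $\re s\ge-1/10$ this function is holomorphic and of polynomial growth, apart from a possible simple pole at $0$. The pole can occur only if $\Pi$ is conjugate self-dual. There is no zero at $s=0$.
\end{fact}

The identity is a comparison of Euler factors. For the properties of the Asai $L$-function see \cite{GS,Kr}.

\section{Circles over a finite field}\label{circles}

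Let $r$ be a large prime, $k=\mathbf F_r$ and $k'=\mathbf F_{r^2}$. A \emph{circle} is a $\GL(2,k')$-translate of $\PP^1(k)$ in $\PP^1(k')$. There are $r^3+r$ circles. Each point lies on $r^2+r$ of them, and each pair of points on $r+1$. We write $f(C)$ for the average of a function $f$ over the circle $C$.

\begin{proposition}\label{propcircle}
If $f:\PP^1(k')\to\C$ has mean zero and $|f|\le1$, then
\[
\sum_C|f(C)|^4\ll r^{2-1/128}
\]
with an absolute implied constant.
\end{proposition}

The incidence numbers give $\sum_C|f(C)|^2\le r^2+1$. Put $\tau=r^{-1/256}$ and $U_0=\{C:|f(C)|\ge\tau\}$. Then $|U_0|\ll\tau^{-2}r^2$, and it suffices to show that
\begin{equation}\label{eqgoal}
|U_0|\ll r^{2-1/128}.
\end{equation}

\subsection{Reduction to a character sum}

Let $V$ be the four-dimensional $k$-space of Hermitian $2\times2$ matrices over $k'$. The determinant is a quadratic form on $V$ of Witt index one. Let $\langle\ ,\ \rangle$ be its bilinear form and $\cQ\subset\PP(V)$ its quadric. Then $\cQ(k)=\PP^1(k')$, and the circles are the sections $C_u=\cQ(k)\cap u^\perp$ with $u\in\PP(V)(k)\setminus\cQ$. We identify $C_u$ with $u$. Put
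\[
D(u,w)=\langle u,w\rangle^2-\langle u,u\rangle\langle w,w\rangle.
\]
For $w\notin\cQ$, the zero set $K_w$ of $D(\cdot,w)$ is the cone of lines through $w$ tangent to $\cQ$. It is geometrically irreducible, and $w$ is its only singular point. For $w\in\cQ$ the zero set $K_w$ is the plane $w^\perp$.

Let $\chi$ be the quadratic character of $k$. The orthogonal complement of a hyperbolic plane in $V$ is anisotropic, and conversely. Hence distinct circles satisfy
\[
|C_u\cap C_w|=1-\chi(D(u,w)).
\]

\begin{lemma}\label{lembilinear}
If $U\subset U_0$ and $|U|\ge r^{3/2}$, there are numbers $e_w$ of modulus one such that
\[
\sum_{u\in U}\Big|\sum_{w\in U}e_w\chi(D(u,w))\Big|\gg\tau^2|U|^2.
\]
\end{lemma}

\begin{proof}
Choose $e_w$ with $e_wf(C_w)=|f(C_w)|$, and let
\[
g=\sum_{w\in U}e_w\Big(\mathbf 1_{C_w}-\frac{r+1}{r^2+1}\Big).
\]
Then $\sum_xf(x)g(x)\ge\tau(r+1)|U|$, so $\sum_x|g(x)|^2\ge\tau^2|U|^2$. On the other hand,
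\[
\sum_x|g(x)|^2=-\sum_{u,w\in U}\bar e_ue_w\chi(D(u,w))+O(r|U|+|U|^2/r),
\]
and the error term is $o(\tau^2|U|^2)$.
\end{proof}

\subsection{Circles on a surface}

\begin{lemma}\label{lemsurface}
A surface $\Sigma\subset\PP(V)_{\bar k}$ of degree at most $d$ contains $O_d(\tau^{-4}r^{3/2})$ points of $U_0$.
\end{lemma}

\begin{proof}
We may assume that $r>d$. A component not defined over $k$ has $O_d(r)$ rational points. So we may also assume that $\Sigma$ is geometrically irreducible, defined over $k$, and different from $\cQ$.

Suppose first that $\Sigma$ is a plane $v^\perp$. Then
\[
\sum_{u\in\Sigma(k)}\Big|\sum_{x\in\cQ(k)\cap u^\perp}f(x)\Big|^2
=\sum_{x,y}f(x)\overline{f(y)}\,\big(\#(x^\perp\cap y^\perp\cap v^\perp)(k)-1\big),
\]
since $f$ has mean zero. The last factor vanishes unless $x,y,v$ are linearly dependent, which happens for $O(r^2)$ pairs $(x,y)$. For these pairs it is $r$, except that it is $r^2+r$ if $x=y=v$. So the sum is $O(r^3)$ and $|U_0\cap\Sigma|\ll\tau^{-2}r$.

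Now let $\deg\Sigma\ge2$. Call a line of $\PP(V)$ \emph{transversal} if it meets $\Sigma$ in exactly $\deg\Sigma$ distinct geometric points. We claim that some tangent line of $\cQ$ is transversal.

A plane cuts $\Sigma$ in a non-reduced curve only if it contains a curve of singular points of $\Sigma$, or is tangent to $\Sigma$ at infinitely many smooth points. Such planes form a family of dimension at most one. Hence there is a point $x\in\cQ(\bar k)\setminus\Sigma$ for which $x^\perp\cap\Sigma$ is reduced. The projection of this curve from $x$ is separable, as $r>d$. So a general line through $x$ in $x^\perp$ is transversal, which proves the claim.

The pairs consisting of a point of $\cQ$ and a tangent line at that point form an irreducible threefold. Transversality is the non-vanishing of a discriminant of degree $O_d(1)$ on it. So only $O_d(r^2)$ rational tangent lines fail to be transversal.

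Through a smooth point $w\in\Sigma(k)\setminus\cQ$ pass $r+1$ rational tangent lines of $\cQ$, and at most $d$ of them lie in $\Sigma$. A line not contained in $\Sigma$ meets it in at most $d$ points. Counting incidences, we find that all but $O_d(r)$ points $w\in\Sigma(k)\setminus\cQ$ lie on a transversal tangent line of $\cQ$.

Fix such a $w$ and such a line, and let $u\ne w$ be another geometric point of $\Sigma$ on the line. Both $\Sigma$ and $K_w$ are smooth at $u$. The line is tangent to $K_w$ there but not to $\Sigma$. Therefore $D(\cdot,w)$ vanishes to order one along a curve $\Gamma\subset\Sigma$ through $u$.

If $D(\cdot,w')$ also vanishes on $\Gamma$, then $w'\in K_{u_1}\cap K_{u_2}$, where $u_1\ne u_2$ are two fixed points of $\Gamma$. This leaves $O(r)$ rational points $w'$. For every other $w'$, the product $D(\cdot,w)D(\cdot,w')$ defines a geometrically irreducible double cover of $\Sigma$. The Lang--Weil estimate \cite{LW} then gives
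\[
\sum_{u\in\Sigma(k)}\chi(D(u,w)D(u,w'))\ll_dr^{3/2}.
\]

Let $U=U_0\cap\Sigma$ and suppose that $|U|\ge r^{3/2}$. By Lemma \ref{lembilinear} and Cauchy's inequality,
\[
\tau^4|U|^4\ll_d|U|\big(|U|^2r^{3/2}+|U|r^3\big).
\]
The lemma follows.
\end{proof}

\subsection{A high moment}

We use the following form of an idea of Xu \cite{Xu}. It is proved in \cite[Section 2]{FKMS}, and complexity is meant in the sense of \cite{QST}.

\begin{fact}\label{factxu}
Let $t$ be the trace function of an $\ell$-adic complex on $\A^N_k$ that is mixed of integral weights. Suppose that
\[
\sum_{x\in\mathbf F_q^N}|t(x;\mathbf F_q)|^{2m}\ll q^B
\]
as $\mathbf F_q$ runs over the finite extensions of $k$. Then for each integer $i$ there is a closed subvariety $Y$ of dimension at most $B-mi$ such that $t(x;k)\ll r^{(i-1)/2}$ for $x\notin Y$. The last implied constant, and the number and degrees of the components of $Y$, are bounded in terms of $N$ and the complexity.
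\end{fact}

\begin{proof}[Proof of Proposition \ref{propcircle}]
For $\mathbf w\in V^{54}$ put
\[
t(\mathbf w;\mathbf F_q)=\sum_{u\in(\PP(V)\setminus\cQ)(\mathbf F_q)}\chi_q\Big(\prod_{i=1}^{54}\frac{D(u,w_i)}{\langle u,u\rangle}\Big),
\]
where $\chi_q$ is the quadratic character of $\mathbf F_q$. This is the trace function of a direct image with compact supports of a Kummer sheaf. That complex is mixed of integral weights by \cite{De}, and has bounded complexity by \cite{QST}. We have
\[
\sum_{\mathbf w}|t(\mathbf w;\mathbf F_q)|^{18}
=\sum_{u_1,\dots,u_{18}}\Big(\sum_{w\in V(\mathbf F_q)}\chi_q\Big(\prod_{i=1}^{18}D(u_i,w)\Big)\Big)^{54}.
\]
There are $O(q^{27})$ tuples in which every $u_i$ occurs an even number of times. For the other tuples the product is not a square over $\bar k$, so the inner sum is $O(q^{7/2})$. The total is $O(q^{27+216}+q^{54+189})=O(q^{243})$.

Apply Fact \ref{factxu} with $m=9$ and $i=4$. It gives $t(\mathbf w;k)\ll r^{3/2}$ outside a subvariety $Y\subset V^{54}$ of bounded degree and dimension at most $207$. Thus $Y$ has codimension at least $9$.

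We may assume that $|U_0|\ge\tau^{-4}r^{3/2}$. Put $\rho=\tau^{-4}r^{3/2}/|U_0|$, so that $r^{-1}\ll\rho\le1$. Let $\tilde U\subset V(k)$ be the set of non-zero vectors above $U_0$.

A hypersurface in $V$ of bounded degree contains a proportion $O(\rho)$ of $\tilde U$. Indeed, the lines through $0$ that it contains lie on a projective surface of bounded degree, to which Lemma \ref{lemsurface} applies. It meets every other line through $0$ in $O(1)$ points.

It follows by induction on $N$ that a subvariety of $V^N$ of bounded degree and codimension at least $c$ contains a proportion $O(\rho^{\lceil c/4\rceil})$ of $\tilde U^N$. For its fibres over the first factor all have codimension at least $c-4$, and those of codimension less than $c$ lie over a hypersurface of bounded degree.

So $Y$ contains a proportion $O(\rho^3)$ of $\tilde U^{54}$. On $Y$ we use the trivial bound $t\ll r^3$. Lemma \ref{lembilinear} and H\"older's inequality now give
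\[
(\tau^2|U_0|^2)^{54}\ll|U_0|^{53}\sum_{\mathbf w\in U_0^{54}}|t(\mathbf w;k)|\ll|U_0|^{107}(r^{3/2}+r^3\rho^3).
\]
Hence $|U_0|\ll\tau^{-108}r^{3/2}+\tau^{-30}r^{15/8}\ll r^{2-1/128}$, which is \eqref{eqgoal}.
\end{proof}

\section{Hecke eigenvalues in a ring class}\label{ringclass}

Let $W$ be a smooth function supported in a fixed compact subset of $(E\otimes\R)^\times$. Let $\|W\|$ be its $C^m$-norm, for a sufficiently large fixed $m$. For $Z\gg1$ and $0\neq\alpha\in\fa$ put
\[
b(\alpha)=\lambda(\alpha\fa^{-1})N(\alpha\fa^{-1})^{-1/2}W(Z^{-1/n}\alpha),
\]
and put $b(0)=0$. This section proves the following estimate.

\begin{proposition}\label{propkey}
There is a constant $A_0$, depending only on $E$ and $\Pi$, with the following property. Let $\eta>0$, and let $\fr$ be a prime of $F$, inert in $E$, of prime norm $r\gg X^\eta$. Let
\[
r^{A_0}\ll S\ll X^{1/A_0},\qquad Q=X/(rS),\qquad Z\le X^{1+\eps}.
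\]
Choose a class $t_\fr$ modulo $\fr$, a class $t_\fs$ modulo each prime $\fs$ with $|\fs|\asymp S$, and a class $t_\fq$ modulo each ideal $\fq$ with $|\fq|\asymp Q$. Then
\[
\frac1{QS}\sum_{\fq,\fs}\Big|\sum_{\substack{\alpha\in t_\fq\cap t_\fs\cap t_\fr\\H(\alpha)>X^{1/4}}}b(\alpha)\Big|\preceq\|W\|\,r^{-1/800},
\]
where the sum is restricted to $\fq,\fs,\fr$ pairwise coprime.
\end{proposition}

We normalize $\|W\|=1$ and take $X$ large, so that $\fr$ is prime to all fixed ideals.

\subsection{The test vector}

Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$. Let $\psi$ be the standard character of $E\bs\A_E$. Give $[G]=\PGL(2,E)\bs\PGL(2,\A_E)$ its invariant probability measure.

The archimedean Kirillov model of $\Pi$ contains $W$. So there is a smooth vector $\phi\in\Pi$, new at every finite place, such that
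\[
\phi(n(x)a(y))=\sum_{\alpha\in\fa}b(\alpha)\psi(\alpha x).
\]
Here $y$ is an idele with archimedean components $Z^{-1/n}$ and with a finite part that depends only on $\fa$. The map $W\mapsto\phi$ is continuous, by the closed graph theorem. Hence $\phi$ and any fixed number of its derivatives are $O(1)$.

Let $\varpi$ be a uniformizer of $F_\fr$, and identify $\OO_E/\fr$ with $k'$. Right translation by $n(z/\varpi)\in\GL(2,E_\fr)$ multiplies $b(\alpha)$ by $\psi_\fr(\alpha z/\varpi)$. The $z\in k'$ for which this factor is trivial on $t_\fr$ form a $k$-line $l$. Put
\[
\phi_\fr(g)=\frac1r\sum_{z\in l}\phi(g\,n(z/\varpi))-\frac1{r^2}\sum_{z\in k'}\phi(g\,n(z/\varpi)).
\]
Then $\phi_\fr$ is invariant under the principal congruence subgroup of level $\N\fr^2$, and
\begin{equation}\label{eqwilton}
\phi_\fr(n(x)a(y))=\sum_{\alpha\in\fa}b_\fr(\alpha)\psi(\alpha x)\ll1,\qquad b_\fr=b\,\mathbf 1_{t_\fr}.
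\end{equation}

\begin{lemma}\label{lemL4}
We have $\int_{[G]}|\phi_\fr|^4\ll r^{-1-1/128}$.
\end{lemma}

\begin{proof}
For $\kappa\in\GL(2,\OO_{E_\fr})$, the value $\phi(g\kappa a(\varpi))$ depends only on $g$ and on $\kappa\cdot0\in\PP^1(k')$. This defines a bounded function on $\PP^1(k')$. Let $f_g$ be that function minus its mean. Since $a(\varpi)n(z/\varpi)=n(z)a(\varpi)$, we have
\[
\phi_\fr(g\kappa a(\varpi))=f_g\big(\kappa(l\cup\{\infty\})\big)+O(1/r).
\]
As $\kappa$ varies, $\kappa(l\cup\{\infty\})$ is uniformly distributed among the $r^3+r$ circles. Apply Proposition \ref{propcircle} and integrate over $g$.
\end{proof}

\subsection{Spectral preliminaries}

For a function $\Psi$ on $[G]$ and $h\in E$ put
\[
\hat\Psi(h)=\int_{E\bs\A_E}\Psi(n(x)a(y))\psi(-hx)\,dx.
\]
Let $B=B_{O(Z)}$ be a box containing the support of $b$ and its difference set.

\begin{lemma}\label{lemspectral}
There is a constant $C$ such that, for $\Psi=|\phi_\fr|^2$ and for $\Psi=|\phi_\fr|^4$,
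\begin{gather*}
\hat\Psi(0)\ll\int_{[G]}\Psi+r^CZ^{-1},\\
\max_h|\hat\Psi(h)|\ll r^CZ^{-1+2\theta+\eps},\qquad
\Big(\sum_h|\hat\Psi(h)|^4\Big)^{1/4}\ll r^CZ^{-1/2+\eps},
\end{gather*}
where $h$ runs over the non-zero elements of $\fa\cap B$.
\end{lemma}

\begin{proof}
We use the spectral expansion of $\Psi$ as in \cite[Section 2]{MV10}. In each representation take an orthonormal basis of factorizable eigenvectors of the archimedean Laplacian. The function $\Psi$ decays rapidly, has bounded derivatives, and has level $\N\fr^2$. By integration by parts and Weyl's law, the absolute values of its spectral coefficients, weighted by any fixed polynomial in the eigenvalue, have total mass $r^{O(1)}$. We may therefore treat one basis vector at a time and ignore factors that are polynomial in $r$ and the eigenvalue.

There are $O(1)$ one-dimensional representations of this level. They contribute $O(\int\Psi)$ to $\hat\Psi(0)$ and nothing to the other coefficients. The constant term of a unitary Eisenstein series at $a(y)$ is $O(|y|^{1/2})=O(Z^{-1})$. This proves the first bound.

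Now take a basis vector of a cuspidal or Eisenstein representation $\sigma$. Let $\fh$ be the part of $h\fa^{-1}$ prime to $\N\fr\fa$ and to the different of $E$. At the primes just excluded and at the infinite places, the normalized local Whittaker function at $a(x)$ is $O(|x|_v^{1/2-\theta-\eps})$; see \cite[Lemma 2.2.3 and Proposition 3.2.3]{MV10}. So the $h$-th coefficient is
\[
\ll|\lambda_\sigma(\fh)|N\fh^{-1/2}(N\fh/Z^2)^{1/2-\theta-\eps}
=Z^{-1}|\lambda_\sigma(\fh)|(Z^2/N\fh)^{\theta+\eps}.
\]
This gives the second bound.

Each $\fh$ has norm $O(Z^2)$ and arises from $O(Z^\eps)$ elements $h\in B$. The Gelbart--Jacquet lift and Rankin--Selberg theory give $\sum_{N\fh\le x}|\lambda_\sigma(\fh)|^4\ll x^{1+\eps}$, with polynomial dependence on $\sigma$. Since $4\theta<1$, the third bound follows by partial summation and Minkowski's inequality.
\end{proof}

\subsection{Global calculations}

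\begin{proof}[Proof of Proposition \ref{propkey}]
Write $\fc=\fq\fs\fr$. Let $\Lambda^0=\OO_F\alpha_0+\fc\fa$, where $\alpha_0\in t_\fq\cap t_\fs\cap t_\fr$. By Lemma \ref{lemlattice}, at most one line $\ell_0$ has $H(\ell_0\cap\Lambda^0)\le X^{1/4}$. Put $\ell_0=0$ if there is none. Every $\alpha\in t_\fq\cap t_\fs\cap t_\fr$ satisfies $F\alpha\cap\fa\subset\Lambda^0$. So for these $\alpha$ the condition $H(\alpha)>X^{1/4}$ says that $\alpha\notin\ell_0$.

Apply \eqref{eqmobius} to $t_\fq$ and $t_\fs$. At the cost of a factor $X^\eps$, it suffices to bound the average of
\[
|\Sigma(\Lambda)|,\qquad\Sigma(\Lambda)=\sum_{\alpha\in\Lambda\setminus\ell_0}b_\fr(\alpha),\qquad
\Lambda=\Lambda_\fq\cap\Lambda_\fs\cap\Lambda_\fr\subset\Lambda^0.
\]
Here $\Lambda_\fr$ is the lattice spanned by $t_\fr$. The lattices $\Lambda_\fq$ and $\Lambda_\fs$ have levels $\fq$ and $\fs$, and each depends only on its own level. Call $\Lambda$ \emph{skew} if it meets some line in a module of height at most $X^{1/4}$. That line is then $\ell_0$.

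\medskip\noindent\emph{Step 1: skew lattices.}
Put $\cL=\Lambda\cap\ell_0$. For $\xi\in\fa/\cL$ put $b_\cL(\xi)=\sum_{\alpha\in\xi}b_\fr(\alpha)$. Parseval's formula on $\fa/\cL$ and \eqref{eqwilton} give
\[
\sum_\xi|b_\cL(\xi)|^2\ll1.
\]
The sum $\Sigma(\Lambda)$ is the sum of $b_\cL(\xi)$ over the non-zero $\xi\in\Lambda/\cL$. This quotient is a rank one lattice of covolume $\gg X/H(\cL)$. As in Lemma \ref{lemlattice}(1), only $O(ZH(\cL)/X)\preceq X^{1/4}$ of these cosets meet $B$.

If $\cL$ and $\xi=\alpha+\cL$ occur for $\fc$, then $|\fc|$ divides the index $[\fa:\cL+\OO_F\alpha]$, which is $O(X^2)$. So a given pair $(\cL,\xi)$ occurs for $\preceq1$ pairs $(\fq,\fs)$. There are $O(X^{1/2})$ modules $\cL$. By Cauchy's inequality the skew lattices contribute
\[
\preceq(QS)^{-1}(QS\,X^{1/4})^{1/2}(X^{1/2})^{1/2}=r^{1/2}X^{-1/8}.
\]

\medskip\noindent\emph{Step 2: differencing.}
From now on $\Lambda$ is not skew. Any one line then contains $O(ZX^{-1/4})$ non-zero points of $\Lambda\cap B$, and these contribute $\preceq Z^{2\theta}X^{-1/4}\preceq X^{-1/32}$. So we may drop the condition $\alpha\notin\ell_0$. By Lemma \ref{lemlattice}(2) we may also assume that $Z\gg X^{1/2}$.

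Let $\Psi=|\phi_\fr|^2$, so that $\hat\Psi(h)=\sum_\alpha b_\fr(\alpha+h)\overline{b_\fr(\alpha)}$. Then
\begin{equation}\label{eqvdc}
\Big|\sum_{\alpha\in\Lambda}b_\fr(\alpha)\Big|^2
\le\sum_{\xi\in\fa/\Lambda}\Big|\sum_{\alpha\in\xi}b_\fr(\alpha)\Big|^2
=\sum_{h\in\Lambda\cap B}\hat\Psi(h).
\end{equation}
We show that the right side is $\preceq r^{-1/400}$ on average. By Parseval's formula and Lemmas \ref{lemL4} and \ref{lemspectral}, for $A_0$ large,
\begin{equation}\label{eql2}
\sum_h|\hat\Psi(h)|^2=\widehat{\Psi^2}(0)\ll r^{-1-1/128}.
\end{equation}
In particular the term $h=0$ is $O(r^{-1/2})$.

For dyadic $H$ with $X^{1/4}\le H\ll Z$, and $0\neq h\in B$, put
\[
\nu_H(h)=\frac1{QS}\#\{(\fq,\fs):h\in\Lambda,\ H<H(Fh\cap\Lambda)\le2H\}.
\]
It remains to bound $\sum_h|\hat\Psi(h)|\nu_H(h)$ for each $H$. Parts (1) and (3) of Lemma \ref{lemlattice} give
\begin{equation}\label{eqnu1}
\|\nu_H\|_1\ll Z/H+ZH/X.
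\end{equation}
Next apply parts (1) and (2) to the intersection of two of the lattices $\Lambda$. Since $\sum_{|\fm|,|\fm'|\le X}|[\fm,\fm']|^{-1}\preceq1$, we obtain
\begin{equation}\label{eqnu2}
\|\nu_H\|_2^2\preceq\frac{Z^2}{r(QS)^2}+\frac ZH\preceq r+\frac XH.
\end{equation}
Finally, H\"older's inequality and Lemma \ref{lemspectral} show that any $\nu\ge0$ supported on the non-zero points of $\fa\cap B$ satisfies
\begin{equation}\label{eqholder}
\sum_h|\hat\Psi(h)|\nu(h)\preceq r^CZ^{-1/2}\|\nu\|_1^{1/2}\|\nu\|_2^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 3: small heights.}
Put $M=r^{4C+4}$. If $H\le X^{3/4}$, then $\|\nu_H\|_1\ll ZX^{-1/4}$. The pointwise bound of Lemma \ref{lemspectral} gives a contribution $\preceq r^CX^{-1/32}$. If $X^{3/4}<H\le X/M$, then \eqref{eqnu1}--\eqref{eqholder} give a contribution $\preceq r^C(H/X)^{1/4}\le r^{-1}$.

\medskip\noindent\emph{Step 4: large heights.}
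Let $H>X/M$. Here we use the prime $\fs$ to remove the term $X/H$ from \eqref{eqnu2}. Put
\[
J=r^{1/1000},\qquad m(h)=\#\{\fs:h\in\Lambda_\fs\}.
\]
Write $\nu_H=\nu'+\nu''$, where $\nu'$ is the part on which $m(h)\le J$.

Suppose that $h$ is counted by $(\fq,\fs)$. Since $\fs\fa\subset\Lambda_\fs$, it lies in
\[
\cH_\fq=\{0\ne h\in\Lambda_\fq\cap\Lambda_\fr\cap B:H(Fh\cap\Lambda_\fq\cap\Lambda_\fr)\gg X/(MS)\}.
\]
This set has $\preceq MS$ points on each line. We have $\nu'\le J(QS)^{-1}\sum_\fq\mathbf 1_{\cH_\fq}$. So the argument for \eqref{eqnu2} gives
\[
\|\nu'\|_2^2\preceq\frac{J^2}{S^2}\Big(\frac{X^2}{rQ^2}+MS\Big)\ll J^2r,
\]
provided that $M\ll S$. By \eqref{eql2}, the contribution of $\nu'$ is $\preceq Jr^{-1/256}\le r^{-1/400}$.

Fix an integer $d$. The ideal $\fq$ has $O(\log X)=o(J)$ prime factors. So if $m(h)>J$, there are $\gg m(h)J^{d-1}$ tuples of distinct primes $\fs_1,\dots,\fs_d$ not dividing $\fq\fr$ with $h\in\bigcap_i\Lambda_{\fs_i}$. Lemma \ref{lemlattice}(2) gives
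\[
\|\nu''\|_1\preceq\frac{J^{1-d}}{QS}\sum_\fq\sum_{\fs_1,\dots,\fs_d}\Big(\frac{Z^2}{rQS^d}+MS\Big)\preceq J^{1-d}Z,
\]
provided that $MS^d\ll X^{1/2}$. By \eqref{eqnu2} and \eqref{eqholder}, the contribution of $\nu''$ is $\preceq r^CJ^{(1-d)/2}M^{1/4}$. This is at most $r^{-1}$ once $d$ is large in terms of $C$.

With $d$ so chosen, take $A_0$ large enough that $M\ll S$, $MS^d\ll X^{1/2}$ and $r^{C+1}\ll X^{1/32}$. Then the average of \eqref{eqvdc} is $\preceq r^{-1/400}$, and Cauchy's inequality completes the proof.
\end{proof}

\section{The average over a Galois orbit}\label{orbit}

Fix a small $\eta>0$ and put $\delta=\eta/10^4$. Call $\fc$ \emph{admissible} if it is a product $\fq\fs\fr$ of pairwise coprime ideals, where $\fr$ is an inert prime of prime norm, $\fs$ is prime, and
\[
|\fr|\ge|\fc|^\eta,\qquad|\fr|^{A_0}\le|\fs|\le|\fc|^{1/A_0}.
\]
For $\Omega$ of conductor $\fc$ and $j\in\{0,1\}$ put
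\[
I_j(\Omega)=\frac1{2\pi i}\int_{(2)}L(1/2+s,\Pi\otimes\Omega)\Gamma_\fc(s)\frac{ds}{s^{j+1}}.
\]
Shifting the contour and using Fact \ref{factfe} gives
\begin{equation}\label{eqafe}
\xi^{(j)}(0)=I_j(\Omega)+(-1)^j\epsilon_\fc\,\Omega(\N)\overline{I_j(\Omega)}.
\end{equation}

We write $\Av$ for the average over the conjugates $\Omega'$ of $\Omega$. A fractional ideal $\fx$ of $E$ is \emph{ambiguous} if $\bar\fx=\fx$. If such an ideal is prime to $\fc$, then $\Omega'(\fx)=\Omega(\fx)=\pm1$ for every $\Omega'$.

\begin{proposition}\label{propmoment}
Fix a fractional ideal $\fb$ of $E$. Among the admissible $\fc$ prime to $\fb$ with $X/2<|\fc|\le X$, all but $O(X^{1-8\delta})$ have the following property. For every $\Omega$ of conductor $\fc$ and order at least $X^{1-\delta}$,
\[
\Av\,\Omega'(\fb)I_j(\Omega')=\frac1{2\pi i}\int_{(2)}\sum_{\substack{(\fn,\fc)=1\\\fn\fb\ \mathrm{ambiguous}}}
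\frac{\lambda(\fn)\Omega(\fn\fb)}{N\fn^{1/2+s}}\,\Gamma_\fc(s)\frac{ds}{s^{j+1}}+O(X^{-\delta/3}).
\]
\end{proposition}

\begin{proof}
For $g\in G_\fc$ put $\kappa(g)=\Av\,\Omega'(g)$. If $\Omega(g)$ has order $d$, then $\kappa(g)$ is the average of $\Omega(g)^a$ over the $a\in(\Z/d\Z)^\times$ with $a\equiv1\bmod(d,f)$. Detecting the congruence with Dirichlet characters gives Gauss sums of modulus at most $\sqrt f$. Hence $\kappa(g)\preceq1/d$. Since $|\ker\Omega|\preceq X^\delta$, we obtain
\begin{equation}\label{eqkappa}
\kappa(g)\preceq X^\delta/\ord(g),\qquad\sum_{g\in G_\fc}|\kappa(g)|\preceq X^\delta.
\end{equation}
The quantity to be evaluated is
\[
\sum_{(\fn,\fc)=1}\frac{\lambda(\fn)\kappa(\fn\fb)}{N\fn^{1/2}}V(N\fn),\qquad
V(x)=\frac1{2\pi i}\int_{(2)}\Gamma_\fc(s)x^{-s}\frac{ds}{s^{j+1}}.
\]
Write $\fn=\fv\fm$ with $\fv$ primitive and $\fm\subset\OO_F$. The finitely many $\fv$ with $\fv\fb$ ambiguous give the main term. We bound the remaining terms in three ranges.

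\medskip\noindent\emph{The range $N\fv>X^{1/2}$.}
The map $G_\fc\to G_\fq\times G_\fs\times G_\fr$ has bounded kernel, and $G_\fc$ has an element of order at least $X^{1-\delta}$. So the product group has a cyclic subgroup of index $I\preceq X^\delta$. Each of its subgroups then has a cyclic subgroup of index at most $I$.

Let $o_\fq,o_\fs,o_\fr$ be the orders of the three components of $g$. Applying the last remark to the product of the cyclic groups that they generate gives $\ord(g)\ge o_\fq o_\fs o_\fr/I$. Thus
\[
\kappa(g)\preceq X^{2\delta}/(o_\fq o_\fs o_\fr).
\]
Also $G_\fq$ has at most $Id$ elements of order $d$, so
\begin{equation}\label{eqmass}
\sum_{g\in G_\fq}1/\ord(g)\preceq X^\delta.
\end{equation}
We need only consider those $\fq$ which satisfy \eqref{eqmass}. The corresponding sums for the primes $\fs$ and $\fr$ are $\preceq1$.

Choose a smooth compactly supported $W_0$ on $(E\otimes\R)^\times$ with
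\[
\sum_{Z\in2^\Z}\ \sum_{u\in\OO_E^\times}W_0(Z^{-1/n}ux)=1.
\]
Write $\fn=\alpha\fa^{-1}$ and insert this partition. The terms with $Z>X^{1+\eps}$ are negligible, by the decay of $V$. In the others, move the integral defining $V$ to $\re s=\eps$. We obtain sums of the coefficients $b(\alpha)$ of Section \ref{ringclass}, with $W=W_0|\cdot|_\infty^{-s}$. The norm $\|W\|$ grows polynomially in $s$, while $\Gamma_\fc(s)$ decays exponentially.

So this range is bounded by an integral over $s$, and a sum over $\fa$ and $Z$, of
\begin{equation}\label{eqmajorant}
X^{2\delta+O(\eps)}\sum_{t_\fq,t_\fs,t_\fr}\frac1{o(t_\fq)o(t_\fs)o(t_\fr)}
\Big|\sum_{\substack{\alpha\in t_\fq\cap t_\fs\cap t_\fr\\H(\alpha)>X^{1/4}}}b(\alpha)\Big|.
\end{equation}
Here $o(t_\fq)$ is the order of $\alpha\fa^{-1}\fb$ in $G_\fq$ for $\alpha\in t_\fq$, and similarly for $\fs$ and $\fr$. This majorant does not depend on $\Omega$.

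Fix $\fr$ and a dyadic range for $|\fs|$. For each modulus choose a class $t$ at random, independently, with probability proportional to $1/o(t)$. Take the expectation of Proposition \ref{propkey}, and use \eqref{eqmass} to bound the normalizing constants. The sum of our majorant over all $\fc$ is then
\[
\preceq X^{3\delta}\sum_{X^\eta\ll|\fr|\le X}\frac X{|\fr|}\,|\fr|^{-1/800}\preceq X^{1-19\delta/2}.
\]
So it is at most $X^{-\delta}$ for all but $O(X^{1-8\delta})$ ideals $\fc$.

\medskip\noindent\emph{The range $X^{4\delta}<N\fv\le X^{1/2}$.}
For fixed $\fv$, the series $\sum_{(\fm,\fc)=1}\lambda(\fv\fm)N(\fv\fm)^{-1/2-s}$ has the same Euler factors as $D_0(s)$ away from $S_0$, $\fc$ and $\fv$. Integrating on $\re s=\eps$ and using Fact \ref{factasai}, we get
\begin{equation}\label{eqline}
\sum_{(\fm,\fc)=1}\frac{\lambda(\fv\fm)}{N(\fv\fm)^{1/2}}V(N(\fv\fm))\preceq N\fv^{-1/2+\theta}=N\fv^{-25/64}.
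\end{equation}
An element of $G_\fc$ corresponds to $O(1)$ pairs consisting of an ideal $\fa$ and a class modulo $\fc$. In each class, the elements of height at most $X^{1/4}$ lie on one line. So each element of $G_\fc$ contains $O(1)$ of our ideals $\fv$. By \eqref{eqkappa}, this range contributes $\preceq X^{\delta-25\delta/16}$.

\medskip\noindent\emph{The range $N\fv\le X^{4\delta}$, with $\fv\fb$ not ambiguous.}
Suppose that each such $\fv\fb$ has order greater than $X^{6\delta}$ in $G_\fc$. Then by \eqref{eqkappa} and \eqref{eqline} the contribution is $\preceq X^{4\delta+\delta-6\delta}$.

To count the other $\fc$, let $h$ be the class number of $E$ and $w$ the number of roots of unity in $E$. Write $(\fv\fb)^h=(\gamma)$ and $u=\gamma/\bar\gamma$. Then $u$ is not a root of unity, and its logarithmic height is $O(\log X)$. If $(\fv\fb)^d$ is trivial in $G_\fc$, then $u^{dw}\equiv1\bmod\fr$. For given $\fv$ and $d$ this allows $O(d\log X)$ primes $\fr$. Summing over $\fv$ and over $d\le X^{6\delta}$ gives $\preceq X^{16\delta}$ primes. They divide $\preceq X^{1-\eta+16\delta}$ of the ideals $\fc$, which is acceptable.
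\end{proof}

\section{Main results}\label{mainresults}

\subsection{Non-vanishing}

Suppose that $\Pi$ is not conjugate self-dual. The primes of $E$ that are split over $F$ have density one. So, by refined strong multiplicity one \cite{Ram}, infinitely many split primes $\fp=\fP\bar\fP$ prime to $\N$ satisfy $\Pi_\fP\not\cong\tilde\Pi_{\bar\fP}$. In this case we call an admissible $\fc$ \emph{good} if some such prime $\fp_0$ with $|\fp_0|\le1/\eta$ does not divide it. If $\Pi$ is conjugate self-dual, every admissible $\fc$ is called good.

\begin{theorem}\label{thmmain}
Let $\delta=\eta/10^4$. For all but $O(X^{1-8\delta})$ good ideals $\fc$ with $X/2<|\fc|\le X$, no character of conductor $\fc$ and order at least $X^{1-\delta}$ is exceptional.
\end{theorem}

\begin{proof}
There are $O(1)$ possibilities for $\fp_0$, so we may fix it. Let $T$ consist of the split primes below $\N$, together with $\fp_0$ when it is defined. Enlarge $S_0$ to contain $T$. Choose $\fP$ above each $\fp\in T$, and put $z(\Omega)=(\Omega(\fP))_{\fp\in T}$. For $z$ in the unit torus of $\C^T$ let
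\[
u_s(z)=\prod_{\fp\in T}\sum_{i,i'\ge0}\lambda(\fP^i\bar\fP^{i'})z_\fp^{i-i'}|\fp|^{-(i+i')(1/2+s)}.
\]
We write $\langle\,\cdot\,\rangle$ for the mean over this torus. Let
\[
D_\Omega(s)=\sum_{\substack{\fn\ \mathrm{ambiguous}\\(\fn,\fc T)=1}}\frac{\lambda(\fn)\Omega(\fn)}{N\fn^{1/2+s}}=D_0(s)R(s).
\]
For a fixed Laurent polynomial $P$, apply Proposition \ref{propmoment} to each monomial and move the contour to $\re s=-1/10$. Outside the permitted set of $\fc$ we get
\begin{equation}\label{eqresidue}
\Av\,P(z(\Omega'))I_j(\Omega')=\operatorname*{Res}_{s=0}\frac{\langle Pu_s\rangle D_0(s)R(s)\Gamma_\fc(s)}{s^{j+1}}+O(X^{-\delta/3}).
\end{equation}

To justify the shift, note that $R(s)$ is a finite product. Its factors are the local factors $L(1/2+s,\Pi_\fP\otimes\Omega_\fP)$ at the non-split primes of $S_0$ not dividing $\fc$, and the inverse Euler factors of $D_0$ at the primes of $\fc$ outside $S_0$. (We take $S_0$ as small as possible.) All are holomorphic and non-zero in $\re s\ge-1/10$. In that half-plane
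\[
\log R(s)\ll1+\sum_{\fp\mid\fc}|\fp|^{-1/2}=o(\log X).
\]
Hence $|R(s)|=X^{o(1)}$, and $R^{(i)}(0)/R(0)=o(\log^iX)$ for $i=1,2$.

Let $e\in\{0,1\}$ be the order of the pole of $D_0$. If $\langle Pu_0\rangle=1$, then by Fact \ref{factasai} the residue in \eqref{eqresidue} equals
\[
(c_j+o(1))R(0)(\log X)^{j+e}
\]
with $c_j\ne0$. It therefore dominates the error term.

Suppose that $\Pi$ is conjugate self-dual. Then $L(s,\Pi\otimes\Omega)$ is real on the real axis, so $I_j(\Omega)$ is real. The root number is $\pm1$. It is the same for all conjugates of $\Omega$, since $\N$ is ambiguous. For $j=j(\Omega)$, equation \eqref{eqafe} becomes
\[
L^{(j)}(1/2,\Pi\otimes\Omega')=2I_j(\Omega').
\]
Choose any $P$ with $\langle Pu_0\rangle=1$. By \eqref{eqresidue}, the left side is non-zero for some conjugate $\Omega'$.

Suppose next that $\Pi$ is not conjugate self-dual, so that $e=0$. We have $\Omega'(\N)=\pm z(\Omega')^{\mathbf n}$ for a fixed $\mathbf n\in\Z^T$, with a sign independent of the conjugate. Apply \eqref{eqresidue} to $P$ and to $\overline{Pz^{\mathbf n}}$, and use \eqref{eqafe}. This gives
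\[
\Av\,P(z(\Omega'))L(1/2,\Pi\otimes\Omega')
=\langle Pu_0\rangle D_\Omega(0)\pm\epsilon_\fc\langle Pz^{\mathbf n}\bar u_0\rangle\overline{D_\Omega(0)}+O(X^{-\delta/3}).
\]
Both $u_0$ and $z^{\mathbf n}\bar u_0$ extend to rational functions of $z_{\fp_0}$. Their poles in $1<|z_{\fp_0}|<\infty$ determine the Satake parameters of $\Pi_{\fP_0}$ and of $\tilde\Pi_{\bar\fP_0}$ respectively. So the two functions are linearly independent. We can therefore fix $P$ with $\langle Pu_0\rangle=1$ and $\langle Pz^{\mathbf n}\bar u_0\rangle=0$. Again some conjugate has a non-zero central value.

In both cases Fact \ref{factgalois} shows that $\Omega$ is not exceptional.
\end{proof}

It remains to see that most characters have large order.

\begin{lemma}\label{lemexponent}
For fixed $\gamma>0$, all but $o(X)$ ideals $\fc$ with $|\fc|\le X$ are such that $G_\fc$ has exponent at least $X^{1-\gamma}$.
\end{lemma}

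\begin{proof}
Fix a small $\sigma>0$. Write $\fc=\fc_0\fc_1$, where $\fc_0$ collects the primes of norm at most $X^\sigma$. The mean of $\log|\fc_0|$ is $O(\sigma\log X)$. So $|\fc_0|\le X^{\gamma/3}$ with $O(\sigma X/\gamma)$ exceptions. With $o(X)$ further exceptions, $|\fc|\ge X/\log X$ and $\fc_1$ is squarefree.

The number of $\fc$ having two distinct prime factors $\fp,\fp'$ of $\fc_1$ with $\gcd(|T_\fp|,|T_{\fp'}|)>\log^3X$ is
\[
\ll X\sum_{d>\log^3X}\Big(\sum_{\substack{1<m\le X\\m\equiv\pm1\bmod d}}\frac1m\Big)^2\ll X/\log X.
\]
For the remaining $\fc$, the group $T_{\fc_1}$ is a product of at most $1/\sigma$ cyclic groups, and its exponent is $\gg|\fc_1|(\log X)^{-3/\sigma^2}$. The same bound holds for $G_\fc$. Now let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmorder}]
By the upper bound sieve and Chebotarev's theorem, all but $O(\eta^{1/4}X)$ ideals of norm at most $X$ have an inert prime factor $\fr$ of prime norm in $[X^\eta,X^{\sqrt\eta}]$. All but $O(\eta^{1/2}X)$ have a prime factor $\fs$ with norm in $[X^{A_0\sqrt\eta},X^{1/(2A_0)}]$. These implied constants are independent of $\eta$, for $X$ large. Only $o(X)$ ideals are divisible by the square of such a prime.

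The density of the $\fc$ for which no prime $\fp_0$ is available also tends to $0$ with $\eta$. Choose $\eta$ so that all these exclusions remove at most $\beta X/2$ ideals.

Let $\fc$ be one of the remaining ideals. Let $\Omega$ be a character of $G_\fc$ of order at least $X^{1-\delta}$, with conductor $\fc'$. Then $|G_{\fc'}|\ge X^{1-\delta}$, so $|\fc'|\ge X^{1-2\delta}$. It follows that $\fr\fs\mid\fc'$ and that $\fc'$ is good.

Apply Theorem \ref{thmmain} at each scale $X'=2^{-i}X\ge X^{1-2\delta}$. The ideals $\fc'$ excluded at scale $X'$ divide $O(X\,X'^{-8\delta})$ of the ideals $\fc$, and the sum of these counts is $o(X)$. This proves the first assertion.

For the second, take $\gamma=\delta/3$ in Lemma \ref{lemexponent}. Then $\widehat{G_\fc}$ has $\preceq X^{\delta/3}d$ elements of order $d$. Sum over the divisors $d<X^{1-\delta}$ of $|G_\fc|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdensity}]
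A positive proportion of the ideals $\fc$ have $\sum_{\fp\mid\fc}|\fp|^{-1}$ below any given positive constant. If that constant is small, then $|G_\fc|\gg|\fc|$ and at least half of the characters of $G_\fc$ have conductor $\fc$. Hence $|\cR(X)|\gg X^2$.

On the other hand, $\sum_{|\fc|\le X}|G_\fc|^2\ll X^3$. So the ideals excluded in Theorem \ref{thmorder} carry $O(\sqrt\beta X^2)$ characters. The others carry $O(X^{2-\delta/2})$ exceptional characters. Let $\beta\to0$.
\end{proof}

\subsection{Ranks of elliptic curves}

\begin{proof}[Proof of Corollary \ref{corrank}]
Let $\Pi$ be the cuspidal representation attached to $A$ over $E$. It has $a_v=b_v=1/2$ and trivial central character. By Faltings' isogeny theorem, it is conjugate self-dual exactly when $A$ is $E$-isogenous to its conjugate.

The order of $L(s,A/E[\fc])$ at $1$ is the sum of the central orders of the functions $L(s,\Pi\otimes\Omega)$ over $\Omega\in\widehat{G_\fc}$. Each of these orders is $O(\log X)$, by Jensen's formula. The statements about analytic ranks now follow from Theorem \ref{thmorder}, after decreasing $\delta$.

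Let $A$ be defined over $F$, and let $m(\Omega)$ be the multiplicity of $\Omega$ in $A(E[\fc])\otimes\C$. Since $A$ has no CM, the theorems of Nekov\'a\v r \cite{Ne07,Ne12} together with \cite{YZZ} apply. They state that $m(\Omega)$ equals the central order of $L(s,\Pi\otimes\Omega)$ whenever that order is $0$ or $1$. This covers every non-exceptional $\Omega$, and with Theorem \ref{thmdensity} it proves the last assertion.

For an arbitrary $\Omega$ of order $d$, let $E_\Omega/E$ be the cyclic extension that it cuts out. The standard $2$-descent bound and the conductor-discriminant formula give
\[
\rank A(E_\Omega)\ll_A[E_\Omega:\Q]+\log|\Delta_{E_\Omega}|\ll d\log X.
\]
All the faithful characters of this extension have the same multiplicity, so $m(\Omega)\ll\log^2X$. The exceptional characters therefore contribute only to the error term.
\end{proof}

\subsection{Classical reformulation}

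Take $F=\Q$ and $E=\Q(\sqrt{-d})$ of discriminant $-d$. Let $f$ be a newform of weight $2k$ on $\Gamma_0(N)$ with $(N,d)=1$, and let $g_\Omega$ be the theta series of $\Omega$. The root number of $L(s,f\times g_\Omega)$ is $-\chi_{-d}(N)$ whenever the conductor of $\Omega$ is prime to $N$.

\begin{corollary}
Each of the following holds for $100\%$ of the ring class characters $\Omega$ of $E$ with conductor prime to the level, ordered by conductor.
\begin{enumerate}
\item If $\chi_{-d}(N)=-1$, the central value of $L(s,f\times g_\Omega)$ is non-zero.
\item If $\chi_{-d}(N)=1$ and $k=1$, its central zero is simple.
\item If $A/E$ is a modular elliptic curve without CM that is not $E$-isogenous to its conjugate, then $L(1,A,\Omega)\ne0$.
\end{enumerate}
\end{corollary}

The modularity hypothesis in (3) holds for all curves over $\Q(i)$ and over several other fields by \cite{CN}. A proof for every imaginary quadratic field has been announced in \cite{OAI}. We have used neither result.

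\end{document}
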